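\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Linear response and order of contact]{Linear response for smooth families tangent to the topological class of a Collet--Eckmann unimodal map}
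\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $t\mapsto f_t$ be a smooth family of $S$-unimodal maps through a Collet--Eckmann map $f_0$, and let $k$ be its order of contact with the topological class of $f_0$. Baladi and Smania proved linear response for families which stay inside the class of a slowly recurrent map, and asked whether tangency ($k\ge2$) is enough. We show that the correct condition is $k\ge3$. For finite $k$, the absolutely continuous invariant measure $\mu_t$ exists on a set of parameters having density one at $0$, and it has a Taylor expansion of order $r$ along this set if and only if $k>2r$. If $k\le2r$, the expansion fails along every subset of positive lower density. For $k=2$ the symmetric derivative still exists. We assume neither symmetry nor slow recurrence. A version for $C^3$ maps contains the theorem of Baladi and Smania.
\end{abstract}

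\maketitle

\section{Introduction}

Let $t\mapsto f_t$ be a smooth family of maps, and suppose that $f_t$ has a unique physical measure $\mu_t$ for all $t$ in a large set $\Omega$ containing $0$. Linear response holds if $t\mapsto\int A\,d\mu_t$ is differentiable at $0$ for each smooth observable $A$. When $\Omega$ is not a neighbourhood of $0$, the derivative is taken along $\Omega$, that is, in the sense of Whitney. For uniformly hyperbolic attractors, linear response is a theorem of Ruelle \cite{Ru97}. For piecewise expanding unimodal maps it can fail. Baladi and Smania \cite{BS08} showed that it holds for them if the family is \emph{horizontal}, that is, tangent at $t=0$ to the topological class of $f_0$.

For smooth unimodal maps, the invariant density has inverse square root singularities, called spikes, along the critical orbit \cite{KN}, \cite{Yo}. Here linear response has been proved for \emph{deformations}, which are families contained in a single topological class. Ruelle \cite{Ru09} treated analytic Misiurewicz maps, and holomorphic Collet--Eckmann families were treated in \cite{BS09}. The main theorem of Baladi and Smania \cite[Theorem 2.13]{BS12} gives differentiability of $\mu_t$ in $(C^1)^*$ for $C^2$ deformations of symmetric $C^4$ maps with topologically slow recurrence.

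At the other extreme are the transversal families. For these, Baladi, Benedicks and Schnellmann \cite{BBS} proved an upper bound $|t|^{1/2}|\log|t||^{C}$ at suitable slowly recurrent parameters. They also proved a lower bound $|t|^{1/2}$, for a particular observable, along particular parameters converging to a mixing Misiurewicz--Thurston parameter.

Between these two cases lie the horizontal families which leave the topological class. The third question in the introduction of \cite{BS12} (see also \cite{Ba}) asks whether they have linear response in the sense of Whitney. Replacing $t$ by $t^2$ in the lower bound of \cite{BBS} suggests that they need not. That example concerns special maps and special parameters, and it does not say which families do have linear response.

\medskip

Our main result, Theorem~\ref{main}, answers the question for Collet--Eckmann maps. To a smooth family we attach an order of contact $k\in\{1,2,\dots,\infty\}$, which can be read off the critical orbit. Horizontality means $k\ge2$. If $k$ is finite, the parameters which are Collet--Eckmann with uniform constants have density one at $0$ (Theorem~\ref{density}). Along these parameters \emph{linear response holds if and only if $k\ge3$}. So the answer is negative for the generic horizontal family, and positive exactly when one more explicit postcritical series vanishes. Horizontality alone does give convergence of $(\mu_t-\mu_{-t})/2t$.

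These statements follow from an expansion (Theorem~\ref{expansion}): up to a small remainder, $\mu_t$ is a polynomial in $t$ plus a term determined by $f_0$ and a multiple of $t^k$. That term is roughly of size $|t|^{k/2}$, and it is not polynomial to this order on any set of positive lower density (Theorem~\ref{sharp}). The same proof gives an estimate for pairs of $C^3$ maps (Theorem~\ref{twomaps}), which contains \cite[Theorem 2.13]{BS12}.

\smallskip

We now describe the ingredients and where they come from. We first solve the twisted cohomological equation for every Collet--Eckmann map, with H\"older solutions (Theorem~\ref{tcethm}). In \cite{BS12}, continuous solutions were obtained under a Benedicks--Carleson condition, and the general case was left open; for analytic maps see \cite{ALM}. We use the bound periods of Bruin, Luzzatto and van Strien \cite{BLS}, which need no recurrence assumption. By iteration we construct a change of variables which conjugates $f_0$ to $f_t$, up to an error of order $t^k$ located mostly near the critical point.

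As in \cite{BS10}, the change of variables replaces the transfer operator of $f_t$ by a weighted transfer operator of $f_0$. Here the two operators differ, and their difference is essentially a translation of the first spike. The regularity of the densities needed for this comes from an induced map as in \cite{ALV}, with smooth cutoffs as in \cite{BS12}.

The parameter exclusion follows the scheme of Tsujii \cite{Ts} and Gao and Shen \cite{GS}, who assume transversality. The approximate conjugacy lets us dispense with it. (Finite order contact at critically finite rational maps appears in \cite{As}.) For the negative results we view the term of size $|t|^{k/2}$ as a half-integral of an infinite Birkhoff sum, and we rescale it at hyperbolic times \cite{ABV}. Half-integrals of spikes were used in \cite{BS21}, and Birkhoff sums were studied as distributions in \cite{GRS}.

\medskip

Several questions remain.

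$\bullet$ If $k=\infty$, we obtain Taylor expansions of all orders along the uniformly Collet--Eckmann parameters, but no lower bound on the measure of these parameters. Which additional conditions give density one?

$\bullet$ Can the Collet--Eckmann condition be replaced by a summability condition?

$\bullet$ For a critical point of order $\ell$ one expects the threshold $k>\ell r$. With several critical points, can the singular terms cancel?

$\bullet$ Does Theorem~\ref{sharp} hold for sets of positive \emph{upper} density?

\medskip

Section~\ref{statements} contains the definitions and the statements. In Section~\ref{sectce} we solve the twisted cohomological equation and construct approximate conjugacies. Section~\ref{sectransfer} deals with transfer operators, and Section~\ref{secparam} with parameter exclusion. The positive results are proved in Section~\ref{secresponse} and the negative ones in Section~\ref{secsharp}. The appendix proves a lemma on function spaces.

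\section{Formal statement of the results}\label{statements}

\subsection{Collet--Eckmann unimodal maps}

We write $X\lesssim Y$ if $X\le CY$ for a uniform constant $C$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. The letter $\eta$ denotes a positive exponent, which may decrease from one occurrence to the next.

Let $I=[-1,1]$ and $c=0$. A $C^3$ map $g:I\to I$ is \emph{$S$-unimodal} if it has negative Schwarzian derivative, $c$ is its only critical point, $g''(c)<0$, $g(\pm1)=-1$, $g'(-1)>1$ and $g(c)<1$. The last two conventions exclude a nonrepelling boundary point and the maps onto $I$. Put
$$c_n=c_n(g)=g^n(c),\qquad D_n=D_n(g)=|(g^n)'(c_1)|.$$
For $K\ge1$ and $\lambda>1$, the \emph{uniform class} $\cC(K,\lambda)$ consists of the $S$-unimodal maps with $D_n\ge K^{-1}\lambda^n$ for all $n\ge0$. A map is \emph{Collet--Eckmann} if it lies in some uniform class.

We use the following classical facts about such a map. Its periodic orbits are repelling, and every open interval has an iterate containing $c$ \cite{dMvS}. Lebesgue measure is ergodic \cite{BL}. There is a unique absolutely continuous invariant probability $\mu_g=\phi_g\,dx$. We write $\mu_g(A)=\int A\,d\mu_g$, and $\cL_g\varphi(y)=\sum_{g(x)=y}\varphi(x)/|g'(x)|$.

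\emph{Throughout, $f$ is a fixed Collet--Eckmann map}, and $\mu=\mu_f$, $\phi=\phi_f$, $\cL=\cL_f$.

\subsection{The infinitesimal conjugacy and the order of contact}

Let $\cH$ be the space of functions on $I$ which vanish at $c$ and are $\beta$-H\"older for every $\beta<1$. Let $\cV$ be the space of functions $v$ such that, for every $\beta<1$,
$$|v(x)-v(y)|\le C_\beta|x-y|^\beta(|x|+|y|).$$
Both are Fr\'echet spaces, with the evident norms (which include the supremum). A bound in $\cH$ or $\cV$ means a bound in each norm. The space $\cV$ contains the $C^2$ functions with $v'(c)=0$, and the functions $X\circ f$ with $X$ Lipschitz. Put
$$J(v)=\sum_{j\ge0}\frac{v(c_j)}{(f^j)'(c_1)}.$$
The function $v$ is \emph{horizontal} if $J(v)=0$.

\begin{theorem}[H\"older solutions of the twisted cohomological equation]\label{tcethm}
If $v\in\cV$ is horizontal, there is a unique continuous function $\alpha$ with
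\begin{equation}\label{tce}
v=\alpha\circ f-f'\alpha,\qquad\alpha(c)=0.
\end{equation}
It belongs to $\cH$, and the linear map $v\mapsto\alpha$ is continuous.
\end{theorem}

\begin{definition}[Order of contact]
A \emph{smooth family} through $f$ is a family of $S$-unimodal maps $f_t$, defined for $t$ near $0$, such that $(t,x)\mapsto f_t(x)$ is $C^\infty$ and $f_0=f$. Its \emph{order of contact} $k$ is the least $j\ge1$ for which the sequence
$$n\mapsto\partial_t^jc_n(f_t)|_{t=0}$$
is unbounded. If there is no such $j$, then $k=\infty$. We write $v=\partial_tf_t|_{t=0}$.
\end{definition}

\begin{proposition}[The obstructions $J_k$]\label{contact}
If $k<\infty$, the limit
$$J_k=\lim_{n\to\infty}\frac{\partial_t^kc_{n+1}(f_t)|_{t=0}}{k!\,(f^n)'(c_1)}$$
exists and is not zero. We have $k\ge2$ if and only if $v$ is horizontal. In that case, with $\alpha$ given by \eqref{tce}, we have $k\ge3$ if and only if
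\begin{equation}\label{second}
J\bigl(\partial_t^2f_t|_{t=0}+2v'\alpha+f''\alpha^2\bigr)=0.
\end{equation}
\end{proposition}

The proof shows that $k$ is the first order in $t$ at which the conjugacy equation $f_t\circ h_t=h_t\circ f$ is obstructed. For example, let $f$ be $C^\infty$, let $w$ be a bump function at $c$ with $J(w)=1$, and let $v$ be smooth and horizontal with $v'(c)=v(\pm1)=0$. Then $f+tv+st^2w$ has $k\ge3$ for exactly one value of $s$, and $k=2$ for all the others.

\subsection{Uniformity of the Collet--Eckmann constants}

\begin{theorem}[Density of uniform parameters]\label{density}
There is a uniform class $\cC_0$ containing $f$ such that, for every smooth family through $f$ with $k<\infty$,
$$|\{t\in[-\tau,\tau]:f_t\notin\cC_0\}|=O(\tau^{1+\eta})\qquad\text{as }\tau\to0.$$
\end{theorem}

\subsection{Linear response}

Let $\cC$ be any uniform class containing $f$. For a smooth family put
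$$\Omega=\{t:f_t\in\cC\},\qquad\mu_t=\mu_{f_t}\quad(t\in\Omega).$$
If $k<\infty$ and $\cC\supset\cC_0$, then $\Omega$ has density one at $0$.

The formulas below involve three objects constructed in Section~\ref{sectransfer}. The first is the number $\phi(c)=\lim_{\rho\to0}\mu([-\rho,\rho])/2\rho$, which is finite and positive. The second is the Young integral $\int\phi\,dF$, defined for $F\in C^\beta$ with $\beta>1/2$. The third is the resolvent $\cR$. If $\varphi$ has some positive Besov regularity, $\cR\varphi$ is the unique $z\in L^1(I)$ with
\begin{equation}\label{defR}
z-\cL z=\varphi-\tfrac12\textstyle\int\varphi\,dx,\qquad\int z\,dx=0.
\end{equation}

Write $\bar A=A-\mu(A)$. We call $A$ \emph{degenerate} if the sum of $\bar A$ vanishes over every periodic orbit which passes close enough to $c$. Smooth coboundaries are degenerate, and their response is trivially differentiable. Degenerate observables are rare. Indeed, $c$ lies in the support of $\mu$, so it is accumulated by recurrent points, and hence by periodic points \cite{CH}. The degenerate observables therefore lie in a countable union of closed hyperplanes of $C^\gamma$, for $0<\gamma\le\infty$.

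A set $E$ has \emph{positive lower density} if $\liminf_{\tau\to0}|E\cap[-\tau,\tau]|/\tau>0$.

\begin{theorem}[Linear response and linear response formula]\label{main}
Let $f_t$ be a smooth family through the Collet--Eckmann map $f$, with order of contact $k$, and let $\gamma>1/2$.
\begin{itemize}
\item[(a)] If $3\le k\le\infty$, then $(\mu_t-\mu)/t$ converges in the norm of $(C^\gamma(I))^*$, as $t\to0$ in $\Omega$, to the functional
\begin{equation}\label{formula}
R_v(A)=\int\phi\,d(\bar A\alpha)-\int A\cdot\cR\cL\Bigl(\frac{v'+f''\alpha}{f'}\,\phi\Bigr)dx.
\end{equation}
\item[(b)] If $k=2$, then $(\mu_t-\mu_{-t})/2t$ converges to $R_v$ in the same norm, as $t\to0$ in $\Omega\cap(-\Omega)$.
\item[(c)] If $k\le2$ and $A\in C^\gamma$ is not degenerate, then $t\mapsto\mu_t(A)$ is not differentiable at $0$ along any subset of $\Omega$ of positive lower density.
\end{itemize}
\end{theorem}

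Theorem~\ref{main} follows from two more precise results. For $y\in I$ put
$$\Gamma_y(x)=(y-x)^{-1/2}\,1_{x<y},\qquad U_A(y)=\int A\cdot\cR\Gamma_y\,dx,\qquad\kappa=\phi(c)\sqrt{2/|f''(c)|}.$$
These depend on $f$ and not on the family. We shall see that
\begin{equation}\label{Uholder}
|U_A(y)-U_A(y')|\le C_\theta\sup|A|\,|y-y'|^\theta\qquad\text{for every }0<\theta<1/2.
\end{equation}

\begin{theorem}[Expansion of the response]\label{expansion}
Let $f_t$ be a smooth family through $f$. Let $r\ge1$ be an integer and $\gamma>r-1/2$. There are $R_0=\mu,R_1,\dots,R_r\in(C^\gamma)^*$ such that, for small $t\in\Omega$ and $\|A\|_{C^\gamma}\le1$,
$$\mu_t(A)=\sum_{j=0}^rt^jR_j(A)+\kappa\bigl[U_A(c_1+J_kt^k)-U_A(c_1)\bigr]+O\bigl(|t|^{\min(r,k/2)+\eta}\bigr).$$
The bracket is omitted if $k=\infty$. If $k\ge2$, then $R_1=R_v$.
\end{theorem}

\begin{theorem}[Sharpness]\label{sharp}
Let $k<\infty$ and $\gamma>\lceil k/2\rceil-1/2$. Suppose that $A\in C^\gamma$ is not degenerate and that $E\subset\Omega$ has positive lower density. Then there is no polynomial $P$ with $\mu_t(A)=P(t)+o(|t|^{k/2})$ as $t\to0$ in $E$.
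\end{theorem}

Thus, for finite $k$ and $\cC\supset\cC_0$, the map $t\mapsto\mu_t\in(C^r)^*$ has a Taylor expansion of order $r$ along $\Omega$ if and only if $k>2r$.

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{expansion} with $r=1$. If $k\ge3$, the bracket is $o(t)$ by \eqref{Uholder}. If $k=2$, it is an even function of $t$. Part (c) follows from Theorem~\ref{sharp}.
\end{proof}

We end with a statement in which $f$ is only $C^3$. Let $d(g)$ be the $C^3$ distance from $g$ to the set of maps in $\cC$ which are topologically conjugate to $f$.

\begin{theorem}[Linear response near the topological class]\label{twomaps}
Let $0<\theta<1/2<\gamma$. Formula \eqref{formula} extends to a bounded linear map $v\mapsto R_v$ from $\{v\in C^3:v'(c)=v(\pm1)=0\}$ to $(C^\gamma)^*$ such that, for all $g\in\cC$ which are $C^3$-close to $f$,
$$\|\mu_g-\mu-R_{g-f}\|_{(C^\gamma)^*}\lesssim\|g-f\|_{C^3}^{1+\eta}+d(g)^\theta.$$
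\end{theorem}

\begin{corollary}\label{cor}
Let $f$ satisfy the topological slow recurrence condition of \cite{BS12}. Let $t\mapsto f_t\in C^3$ be differentiable at $0$, with $f_0=f$ and all $f_t$ $S$-unimodal and topologically conjugate to $f$. Then $t\mapsto\mu_{f_t}\in(C^\gamma)^*$ is differentiable at $0$ for every $\gamma>1/2$, with derivative $R_v$. Moreover $R_v(A-A\circ f)=\int(A'\circ f)\,v\,d\mu$ for $A\in C^1$.
\end{corollary}

\begin{proof}
By \cite[Proposition 5.1]{BS12}, the maps which are conjugate and $C^3$-close to $f$ lie in one uniform class. For this class $d(f_t)=0$, and Theorem~\ref{twomaps} applies. For the last claim, divide $(\mu_{f_t}-\mu)(A-A\circ f)=\mu_{f_t}(A\circ f_t-A\circ f)$ by $t$.
\end{proof}

Topological slow recurrence is invariant under conjugacy, so the corollary applies at every parameter of a deformation. This gives \cite[Theorem 2.13]{BS12}, without symmetry and with less smoothness of the maps, the family and the observables.

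\section{Proof of Theorem~\ref{tcethm}, and approximate conjugacies}\label{sectce}

\subsection{Expansion and bound periods}

All maps $g$ below are $S$-unimodal and $C^3$-close to $f$. In particular $|g'(x)|\asymp|x|$ and $|g'|\le L:=1+\sup|f'|$. We use the following known property of Collet--Eckmann maps (see \cite[Lemma 3.1]{BS12} and its proof): there is $\sigma_0>1$ such that
\begin{equation}\label{nowicki}
|(f^n)'(x)|\gtrsim\sigma_0^n\min_{0\le i<n}|f^i(x)|\qquad(x\in I,\ n\ge1).
\end{equation}

\begin{lemma}[Expansion during free periods]\label{free}
Let $1<\sigma<\sigma_0$. There is $K_1>0$ such that, for each $\delta\in(0,1]$ and each $g$ in a neighbourhood of $f$ depending on $\delta$,
$$|(g^n)'(x)|\ge K_1\sigma^n\min(1,\delta/|g^n(x)|)\quad\text{if }|g^i(x)|\ge\delta/2\text{ for }0\le i<n.$$
\end{lemma}

\begin{proof}
Apply \eqref{nowicki} at time $n+1$ and divide by $|f'(f^n(x))|$ (use continuity if $f^n(x)=c$). This proves the inequality for $f$, with $\delta/4$ in the hypothesis, with rate $\sigma_0$, and with a constant which we call $2K_1$. Choose $N$ with $K_1\delta\sigma_0^N\ge\sigma^N$. For $n\le N$ the inequality persists near $f$, with rate $\sigma_0$ and constant $K_1$. Cut a longer orbit into blocks of length $N$, followed by one shorter block.
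\end{proof}

For $j\ge1$ put $q_j=D_{j-1}/|c_j|$, with $q_j=\infty$ if $c_j=c$. Fix a small $\gamma_0>0$. Following \cite{BLS}, the \emph{bound period} of a point $x$ with $0<|x|\le1/2$ is
$$p(x)=\inf\{j\ge1:j^2x^2q_j\ge\gamma_0\}.$$

\begin{lemma}[Bound periods]\label{bound}
Let $p=p(x)$.
\begin{itemize}
\item[(a)] If $|y|\le2|x|$ and $1\le j\le p$, then
$$|g^j(y)-c_j|\asymp y^2D_{j-1},\qquad|(g^j)'(y)|\asymp|y|D_{j-1},\qquad|(g^j)''(y)|\lesssim D_{j-1}.$$
If also $j<p$, then $|g^j(y)-c_j|\le|c_j|/2$ and $x^2D_j\lesssim c_j^2$.
\item[(b)] If $p<\infty$, then $|(g^p)'(x)|\gtrsim D_p^{1/2}/p$ and
$$p^{-2}(|g^p(x)|+|c_p|)\lesssim|g^p(x)-c_p|\asymp|x|\,|(g^p)'(x)|.$$
\item[(c)] If $D_j\ge K^{-1}\lambda^j$ for $j\le p$, then $p\asymp\log(1/|x|)$ and $|(g^p)'(x)|\gtrsim\lambda^{p/3}$, with constants depending on $K$ and $\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $|(g^{j-1})'|/D_{j-1}$ lies in $[1/2,2]$ on $[g(y),c_1]$, as it does for $j=1$. This gives the first two estimates of (a) at time $j$. If $j<p$, it follows that $|g^j(y)-c_j|\le C\gamma_0j^{-2}|c_j|$. So $\log|g'|$ varies by at most $C\gamma_0j^{-2}$ between these two points. For small $\gamma_0$ these bounds add up to less than $\log2$, and the induction continues. Next,
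$$\frac{|(g^j)''(y)|}{|(g^j)'(y)|}\lesssim\frac1{|y|}+\sum_{1\le i<j}|y|q_i\lesssim\frac1{|y|}.$$
The last claim of (a) follows from $x^2q_j\le\gamma_0$ and $D_j\asymp|c_j|D_{j-1}$.

Part (b) follows from (a) and $x^2D_{p-1}\ge\gamma_0p^{-2}|c_p|$. For (c), use (b) and the bounds $\lambda^j\lesssim D_{j-1}\le q_j\asymp D_{j-1}^2/D_j\lesssim L^{2j}$.
\end{proof}

If $g\in\cC(K,\lambda)$, then $|c_j|\asymp D_j/D_{j-1}$ gives
\begin{equation}\label{late}
|c_j|\gtrsim L^{-j}\quad(j\ge1),\qquad\text{and so}\qquad\sum_{j\ge1:\,|c_j|\le\rho}\lambda^{-j/2}\lesssim\rho^\eta.
\end{equation}

\subsection{Solving the twisted cohomological equation}

\begin{proof}[Proof of Theorem~\ref{tcethm}]
The difference of two solutions vanishes at all preimages of $c$. These are dense, which gives uniqueness.

Let $f\in\cC(K,\lambda)$ and fix $0<\eps<1/2$. Normalise $v$ so that $|v|\le1$ and $|v(x)-v(y)|\le|x-y|^{1-\eps/2}(|x|+|y|)$. For any function $\alpha$ with $\alpha(c)=0$, continuous or not, put
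$$N(\alpha)=\sup_{x\ne c}|\alpha(x)|/|x|^{1-\eps},\qquad e=\alpha\circ f-f'\alpha-v.$$
We write $F[x,y]=(F(x)-F(y))/(x-y)$ and $x_j=f^j(x)$. For $x\ne y$ with $xy\ge0$,
\begin{equation}\label{telescope}
\frac{e(x)-e(y)}{x_1-y_1}=\alpha[x_1,y_1]-\alpha[x,y]-G(x,y)-\frac{v(x)-v(y)}{x_1-y_1},
\end{equation}
where
$$G(x,y)=\frac{(f'(x)-f[x,y])\alpha(x)-(f'(y)-f[x,y])\alpha(y)}{x_1-y_1}.$$
Since $|x_1-y_1|\asymp|x-y|(|x|+|y|)$, we have
\begin{equation}\label{increments}
|G(x,y)|\lesssim\frac{N(\alpha)}{(|x|+|y|)^\eps},\qquad\Bigl|\frac{v(x)-v(y)}{x_1-y_1}\Bigr|\lesssim|x-y|^{-\eps/2}.
\end{equation}

\emph{An induced equation.} Let $\delta$ be small; $o(1)$ refers to $\delta\to0$. We look for $\alpha$ with $N(\alpha)<\infty$ such that
\begin{equation}\label{induced}
e(x)=0\ \text{ if }|x|>\delta,\qquad\sum_{j=0}^{p(x)-1}\frac{e(x_j)-e(c_j)}{x_{j+1}-c_{j+1}}=0\ \text{ if }0<|x|\le\delta.
\end{equation}
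Given $\alpha$ on $[-\delta,\delta]$, we extend it to $I$ by
$$\alpha(x)=\frac{\alpha(x_n)}{(f^n)'(x)}-\sum_{j<n}\frac{v(x_j)}{(f^{j+1})'(x)}.$$
Here $n$ is the first entry time of $x$ into $[-\delta,\delta]$, and the first term is omitted if $n=\infty$. The first condition in \eqref{induced} then holds. By Lemma~\ref{free}, the extension multiplies $N(\alpha)$ by at most $\max(1,K_1^{-1})$ and adds at most a constant $C_\delta$.

By \eqref{telescope}, the second condition reads, with $p=p(x)$,
\begin{equation}\label{fixed}
\frac{f'(x)\alpha(x)}{x_1-c_1}=\alpha[x_p,c_p]-\sum_{j=1}^{p-1}G(x_j,c_j)-\sum_{j=0}^{p-1}\frac{v(x_j)-v(c_j)}{x_{j+1}-c_{j+1}}.
\end{equation}
The left side has size $|\alpha(x)/x|$. We estimate the right side with Lemma~\ref{bound} and \eqref{increments}. The first term is
$$\lesssim N(\alpha)p^2|x_p-c_p|^{-\eps}\lesssim N(\alpha)p^2\lambda^{-\eps p/3}|x|^{-\eps}=o(1)N(\alpha)|x|^{-\eps}.$$
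For $1\le j<p$ we have $|x/c_j|\lesssim\lambda^{-j/2}$. By dominated convergence, the first sum is also $o(1)N(\alpha)|x|^{-\eps}$. The second sum is $O(|x|^{-\eps})$, because $|x_j-c_j|\gtrsim x^2\lambda^j$. So for small $\delta$, \eqref{fixed} is the fixed point equation of an affine contraction for the norm $N$. This gives a solution of \eqref{induced} with $N(\alpha)\le C_\eps$.

\emph{The error $e$ vanishes.} It is bounded. If $1\le j<p(x)$ and $|c_j|>2\delta$, then $|x_j|>\delta$, so that $e(x_j)=e(c_j)=0$. Hence \eqref{induced} gives, for $0<|x|\le\delta$,
$$|e(x)-e(c)|\lesssim\sup|e|\sum_{j\ge1:\,|c_j|\le2\delta}D_j^{-1}=o(1)\sup|e|.$$
The series $J(\alpha\circ f-f'\alpha)$ telescopes to $0$, and $J(v)=0$. Thus $0=J(e)=e(c)+o(1)\sup|e|$. For small $\delta$ these two estimates force $e\equiv0$.

\emph{H\"older continuity.} Let $0<\ell=y-x\le1$ and $T_j=f^j([x,y])$. Let $n\ge0$ be the first time at which $T_n$ meets $[-\ell,\ell]$. By \eqref{nowicki}, $|T_j|\gtrsim\sigma_0^j\ell^2$ for $j\le n$, so $n\lesssim\log(2/\ell)$. Also $|T_n|\gtrsim\ell$. This is clear unless $T_n\subset[-2\ell,2\ell]$, and in that case it follows from Lemma~\ref{free} with $\delta=\ell$. Therefore
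$$|\alpha[x_n,y_n]|\lesssim(\ell+|T_n|)^{1-\eps}/|T_n|\lesssim\ell^{-\eps}.$$
By \eqref{telescope} and \eqref{increments}, each of the $n$ steps changes $\alpha[x_j,y_j]$ by $O(\ell^{-\eps})$. So $|\alpha[x,y]|\lesssim\ell^{-\eps}\log(2/\ell)$. By uniqueness, $\alpha$ does not depend on $\eps$.
\end{proof}

\subsection{Approximate conjugacies}\label{approx}

Fix an even $C^\infty$ function $\xi:\mathbb R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Put $\xi_\rho(x)=\xi(x/\rho)$. By \eqref{late}, $J(\xi_\rho)=1+O(\rho^\eta)$. Fix a small $\rho_0$ and put $w=\xi_{\rho_0}/J(\xi_{\rho_0})$. Theorem~\ref{tcethm} gives a continuous operator $\cA:\cV\to\cH$ with
\begin{equation}\label{defA}
(\cA v)\circ f-f'\,\cA v=v-J(v)w.
\end{equation}
If $v(\pm1)=0$, then \eqref{defA} shows that $\cA v(\pm1)=0$. We extend all maps to $\mathbb R$ by a fixed linear extension operator which is bounded on every $C^j$.

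\begin{lemma}[Conjugacy up to one obstruction]\label{picard}
For each $m\ge1$ there are $a_m(g)\in\cH$ and $\Delta_m(g)\in\mathbb R$, which are Lipschitz functions of $g\in C^3$ near $f$ and vanish at $g=f$, with the following properties. Put $\tau=\|g-f\|_{C^3}$ and $h=\id+a_m(g)$. Then $h(\pm1)=\pm1$, $a_m(g)=\cA(g-f)+O(\tau^2)$ in $\cH$, and
\begin{equation}\label{conj}
g\circ h-h\circ f=\Delta_m(g)\,w+O(\tau^{m+1})\qquad\text{uniformly on }I.
\end{equation}
For a smooth family, $a_m(f_t)$ and $\Delta_m(f_t)$ are $C^\infty$ functions of $t$.
\end{lemma}

\begin{proof}
Multiplication maps $\cH\times\cH$ continuously into $\cV$, because
$$|x-y|^\beta(|x|+|y|)^\beta\le|x-y|^{2\beta-1}(|x|+|y|).$$
For $a\in\cH$ put
$$V(g,a)=g\circ(\id+a)-f-f'a=g-f+a\int_0^1\bigl(g'\circ(\id+sa)-f'\bigr)ds.$$
This belongs to $\cV$ and is Lipschitz in $g$. We also have
$$V(g,a)-V(g,\tilde a)=(a-\tilde a)\int_0^1\bigl(g'\circ(\id+\tilde a+s(a-\tilde a))-f'\bigr)ds.$$
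If $a$ and $\tilde a$ are $O(\tau)$ in $\cH$, so is the last integral, since $f''$ is Lipschitz.

Define $a_0=0$, $a_m=\cA V(g,a_{m-1})$ and $\Delta_m=J(V(g,a_{m-1}))$. By induction, these are Lipschitz in $g$, and $a_m-a_{m-1}=O(\tau^m)$ in $\cH$. By \eqref{defA}, the left side of \eqref{conj} equals $\Delta_mw+V(g,a_m)-V(g,a_{m-1})$, which gives \eqref{conj}. The last claim holds because composition on the left with a smooth function is a smooth operation on H\"older spaces.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{contact}]
Put $h_t=\id+a_m(f_t)$. Suppose that $\Delta_m(f_t)=\Theta t^l+O(t^{l+1})$ with $1\le l\le m$, where $\Theta$ may be zero. By \eqref{conj} and induction on $n$,
$$c_{n+1}(f_t)=h_t(c_{n+1})+\Theta t^l(f^n)'(c_1)\sum_{j=0}^n\frac{w(c_j)}{(f^j)'(c_1)}+O_n(t^{l+1}).$$
The $t$-derivatives of $h_t(c_{n+1})$ are bounded in $n$, and the sum tends to $J(w)=1$. So $k>l$ if $\Theta=0$, while $k=l$ and $J_k=\Theta$ if $\Theta\ne0$. We have shown that
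\begin{equation}\label{Deltat}
\Delta_m(f_t)=J_kt^k+O(t^{k+1})\ \text{ if }k\le m,\qquad\Delta_m(f_t)=O(t^{m+1})\ \text{ if }k>m.
\end{equation}
Finally, with $\alpha=\cA v$,
$$V(f_t,a_1(f_t))=tv+\tfrac12t^2\bigl(\partial_t^2f_t|_{t=0}+2v'\alpha+f''\alpha^2\bigr)+O(t^3).$$
Applying $J$ gives $\Delta_2(f_t)$, and hence the criteria for $k\ge2$ and $k\ge3$.
\end{proof}

The map $h$ need not be injective, so we shall replace it by an interpolant. If $1/\ell$ is an integer, let $F_\ell$ be the piecewise affine interpolant of $F\in C^\beta(I)$ on the grid $\ell\mathbb Z\cap I$, of mesh $\ell$. Then
\begin{equation}\label{interp}
|F_\ell'|\le\ell^{\beta-1}\|F\|_{C^\beta},\qquad\|F-F_\ell\|_{C^{\beta'}}\lesssim\ell^{\beta-\beta'}\|F\|_{C^\beta}\quad(0\le\beta'\le\beta<1).
\end{equation}

\section{Transfer operators and the resolvent $\cR$}\label{sectransfer}

\subsection{The spaces $\cB_s$}

Let $\|\chi\|_{BV}=\|\chi\|_1+\var\chi$. For $0<s<1$, let $\cB_s$ be the Besov space of those $\varphi\in L^1(I)$ for which
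$$\|\varphi\|_{(s)}=\sup_{0<\eps\le1}\eps^{-s}\inf_{\chi\in BV}\bigl(\|\varphi-\chi\|_1+\eps\|\chi\|_{BV}\bigr)<\infty.$$
For example, the functions $\Gamma_y$ are bounded in $\cB_{1/2}$, and $\|\Gamma_y-\Gamma_{y'}\|_1\lesssim|y-y'|^{1/2}$. The next lemma is proved in the appendix.

\begin{lemma}\label{besov}
\begin{itemize}
\item[(a)] We have $\|\varphi\|_{(\theta s)}\le\|\varphi\|_1^{1-\theta}\|\varphi\|_{(s)}^\theta$ for $0<\theta<1$, and $\int|x|^{-\theta}|\varphi|\,dx\lesssim\|\varphi\|_{(s)}$ for $\theta<s$. Multiplication by a $BV$ function and composition with a bi-Lipschitz homeomorphism of $I$ are bounded on $\cB_s$.
\item[(b)] Let $T_1,T_2:I\to\mathbb R$ be Lipschitz with $1/2\le T_i'\le2$, and let $|T_1-T_2|\le\eps\le1$ on a set $E$. Then, with $\varphi$ extended by zero,
$$\int_E|\varphi\circ T_1-\varphi\circ T_2|\,dx\lesssim\eps^s\|\varphi\|_{(s)}.$$
\item[(c)] If $1-s<\beta<1$, there is a bounded bilinear form $\int\varphi\,dF$ on $\cB_s\times C^\beta$, equal to $\int\varphi F'\,dx$ when $F$ is Lipschitz.
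\item[(d)] Call a linear operator $T$ defined on $W^{1,1}(I)$ \emph{admissible} if
$$\|T\chi\|_{(1/2)}\lesssim\|\chi\|_{BV},\qquad\|T\chi\|_1\le C_\eps\|\chi\|_1^{1-\eps}\|\chi\|_{BV}^\eps\quad(0<\eps<1).$$
Such a $T$ extends to a bounded operator $\cB_s\to\cB_{s/3}$ for every $s$, and
\begin{equation}\label{tame}
\|T\varphi\|_1\le C_{s,\eps}\|\varphi\|_1^{1-\eps}\|\varphi\|_{(s)}^\eps\qquad(0<\eps<1).
\end{equation}
\item[(e)] The operator $\cL$, and multiplication by $F/f'$ with $F\in\cH$, are admissible.
\end{itemize}
\end{lemma}

\subsection{Uniform description of the invariant densities}

\begin{proposition}[Regular part and spikes]\label{dens}
Let $\cC=\cC(K,\lambda)$ contain $f$. For $g\in\cC$ near $f$ we have $\phi_g=\psi_g+\sum_{j\ge1}\phi_{g,j}$, and the following hold uniformly in $g$.
\begin{itemize}
\item[(a)] The function $\psi_g$ is bounded in $W^{1,1+\eta}(I)$, and $\psi_g(c)>0$.
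\item[(b)] The function $\phi_{g,j}$ is supported in $\{|x-c_j(g)|\le|c_j(g)|/2\}$. Moreover $\|\cL_g\phi_{g,j}\|_{(1/2)}\lesssim\lambda^{-j/2}$ and $\|\phi_g\|_{(1/2)}\lesssim1$.
\item[(c)] For every interval $T\ni c$ we have $\mu_g(T)=|T|\,(\psi_g(c)+O(|T|^\eta))$.
\end{itemize}
In particular $\phi(c)=\psi_f(c)>0$.
\end{proposition}

\begin{proof}
Let $\delta$ be small and $r_i=2^{-i}\delta$. Put $\zeta_0=1-\xi_\delta$ and $p_0=1$. For $i\ge1$ put $\zeta_i=\xi_{2r_i}-\xi_{r_i}$ and $p_i=p(r_i)$. The $\zeta_i$ form a partition of unity on $I\setminus\{c\}$. By Lemma~\ref{bound}, $|(g^{p_i})'|\gtrsim r_i^{-\eta}$ on the support of $\zeta_i$ for $i\ge1$. We fix $\delta$ so that these derivatives are at least $\sigma/K_1$, and we take $g$ in the neighbourhood given by Lemma~\ref{free}. Define
$$\cK\chi=\sum_{i\ge0}\cL_g^{p_i}(\zeta_i\chi),\qquad\Pi\chi=\sum_{i\ge0}\sum_{0\le j<p_i}\cL_g^j(\zeta_i\chi).$$
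The operator $\cK$ is positive and preserves integrals. On bounded functions,
\begin{equation}\label{commute}
(\id-\cL_g)\Pi=\id-\cK.
\end{equation}

\emph{The operator $\Pi$.} We have $\Pi\chi=\chi+\sum_{j\ge1}\cL_g^j(\hat\zeta_j\chi)$, where $\hat\zeta_j=\xi_{2r_i}$ for the least $i$ with $p_i>j$. Lemma~\ref{bound}(a) applies on the support of $\hat\zeta_j$ up to time $j+1$. This support has length $\lesssim|c_j|\lambda^{-j/2}$, and $g^j$ maps it into $\{|x-c_j|\le|c_j|/2\}$. By \eqref{late}, for any interval $T\ni c$,
\begin{equation}\label{nearc}
\int_T|\Pi\chi-\chi|\,dx\lesssim|T|^{1+\eta}\sup|\chi|.
\end{equation}
Let $n\in\{j,j+1\}$. On the part of the support where $|x|\ge(\eps/D_{n-1})^{1/2}$, the function $1/|(g^n)'|$ has supremum and variation $\lesssim(\eps D_{n-1})^{-1/2}$. The remaining part has length $\lesssim(\eps/D_{n-1})^{1/2}$. Hence
\begin{equation}\label{spike}
\|\cL_g^n(\hat\zeta_j\chi)\|_{(1/2)}\lesssim\lambda^{-j/2}\|\chi\|_{BV},\qquad\|\Pi\chi\|_{(1/2)}\lesssim\|\chi\|_{BV}.
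\end{equation}

\emph{The Lasota--Yorke inequality.} For $\chi\in W^{1,1}$ we have $(\cK\chi)'=\cK_1\chi'+\cK_2\chi$, where
$$\cK_1\varphi=\sum_i\cL_g^{p_i}(\vartheta_i\varphi),\qquad\cK_2\varphi=\sum_i\cL_g^{p_i}(\vartheta_i'\varphi),\qquad\vartheta_i=\zeta_i/(g^{p_i})'.$$
Consider a composition of $n$ branches $g^{p_i}$, each restricted to the support of $\zeta_i$. Apply Lemma~\ref{free} to each maximal run of indices $i=0$. Every run except a final one ends in $[-\delta,\delta]$, and is followed by a branch with derivative at least $\sigma/K_1$. So the composition has derivative $\gtrsim\sigma^n$, and
\begin{equation}\label{K1}
|\cK_1^n\varphi|\lesssim\sigma^{-n}\cK^n|\varphi|.
\end{equation}
By Lemma~\ref{bound}, both $|\vartheta_i'|$ and $\cL_g^{p_i}|\vartheta_i'|$ have supremum $\lesssim r_i^{-1}$ and integral $\lesssim r_i^\eta$. Hence, for some $q>1$ and every $\eps>0$,
\begin{equation}\label{K2}
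\|\cK_2\chi\|_{L^q}\lesssim\sup|\chi|,\qquad\|\cK_2\chi\|_1\le\eps\sup|\chi|+C_\eps\|\chi\|_1.
\end{equation}
In particular $\cK$ is bounded on $W^{1,1}$. In the identity
\begin{equation}\label{Kn}
(\cK^n\chi)'=\cK_1^n\chi'+\sum_{j<n}\cK_1^j\cK_2\cK^{n-1-j}\chi,
\end{equation}
take $n$ large and then $\eps$ small. This gives $\|\cK^n\chi\|_{BV}\le\frac12\|\chi\|_{BV}+C\|\chi\|_1$ for one value of $n$. So there is $\theta<1$ with
\begin{equation}\label{LY}
\|\cK^n\chi\|_{BV}\lesssim\theta^n\|\chi\|_{BV}+\|\chi\|_1\qquad(n\ge0,\ \chi\in W^{1,1}).
\end{equation}

\emph{The fixed point.} The inclusion $W^{1,1}\subset L^1$ is compact. By \eqref{LY} and Hennion's theorem \cite{He}, the essential spectral radius of $\cK$ on $W^{1,1}$ is less than $1$. So $\id-\cK$ is Fredholm of index zero. Its range consists of functions of integral zero, so its kernel is not trivial.

Let $\psi\ge0$ be a nonzero fixed point. By \eqref{commute}, $\Pi\psi\ge\psi$ is fixed by $\cL_g$. It has a positive lower bound on some open interval, hence on each iterate of that interval, hence near $c$. By \eqref{nearc}, $\psi(c)>0$. The positive and negative parts of any real fixed point are fixed. So a fixed point which vanishes at $c$ is zero, and the kernel is spanned by one function $\psi_g\ge0$.

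Normalise it by $\Pi\psi_g=\phi_g$. Then $\|\psi_g\|_1\le1$, and \eqref{LY} gives $\|\psi_g\|_{BV}\lesssim1$. By \eqref{LY} with $\chi=1$, the powers of $\cK$ are uniformly bounded on $L^\infty$, and hence on $L^q$. Letting $n\to\infty$ in \eqref{Kn} and using \eqref{K1} and \eqref{K2}, we get $\|\psi_g'\|_{L^q}\lesssim1$. This proves (a). With $\phi_{g,j}=\cL_g^j(\hat\zeta_j\psi_g)$, parts (b) and (c) follow from \eqref{spike} and \eqref{nearc}.
\end{proof}

\subsection{The resolvent}

\begin{proposition}\label{resolvent}
Equation \eqref{defR} defines an admissible operator $\cR$, and
\begin{equation}\label{Rid}
\cR(\varphi-\cL\varphi)=\varphi-\phi\textstyle\int\varphi\,dx\qquad(\varphi\in\cB_s,\ 0<s<1).
\end{equation}
\end{proposition}

\begin{proof}
The fixed points of $\cL$ in $L^1$ are the multiples of $\phi$. This gives uniqueness in \eqref{defR}, and it gives \eqref{Rid} once $\cR$ is defined.

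Take $g=f$ in the previous proof. Since its kernel is spanned by $\psi_f\ge0$, the operator $\id-\cK$ is invertible on the functions of integral zero in $W^{1,1}$. For such a function $\chi$ put $\tilde\chi=(\id-\cK)^{-1}\chi$. By \eqref{commute}, $\cR\chi=\Pi\tilde\chi-\phi\int\Pi\tilde\chi$. So \eqref{spike} gives $\|\cR\chi\|_{(1/2)}\lesssim\|\chi\|_{BV}$.

From $\tilde\chi=\sum_{j<n}\cK^j\chi+(\id-\cK)^{-1}\cK^n\chi$ and \eqref{LY} we get
$$\|\tilde\chi\|_1\lesssim\inf_{n\ge1}\bigl(n\|\chi\|_1+\theta^n\|\chi\|_{BV}\bigr)\le C_\eps\|\chi\|_1^{1-\eps}\|\chi\|_{BV}^\eps.$$
By Lemma~\ref{bound}(c) and H\"older's inequality,
$$\|\Pi\tilde\chi\|_1\lesssim\int|\tilde\chi|\log(2/|x|)\,dx\le C_\eps\|\tilde\chi\|_1^{1-\eps}\sup|\tilde\chi|^\eps.$$
Since $\cR1=0$, the operator $\cR$ is admissible. Equation \eqref{defR} passes to $\cB_s$ by continuity.
\end{proof}

Applying \eqref{tame} to $\cR(\Gamma_y-\Gamma_{y'})$ proves \eqref{Uholder}. We have not assumed that $\mu$ is mixing.

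\section{Proof of Theorem~\ref{density}: uniformity of constants for most parameters}\label{secparam}

Let $f\in\cC(K,\lambda)$, and take $\sigma\le\lambda^{1/3}$ in Lemma~\ref{free}. Choose $\beta\in(0,1)$ with $L^\beta\le\lambda^{1/2}$. Put
$$K_0=2K,\qquad\lambda_0=\sigma^{1/2},\qquad\lambda_1=\lambda_0^{1+\beta/4}<\sigma,\qquad\cC_0=\cC(K_0,\lambda_0),$$
and fix $\eps>0$ with $\lambda_1e^{-2\eps}>\lambda_0$. We write $c_j(t)$, $D_j(t)$, $q_j(t)$ for the quantities attached to $f_t$. A parameter $t$ is \emph{good up to time $n$} if $D_j(t)\ge K_0^{-1}\lambda_0^j$ for $j\le n$.

As in \eqref{late}, we may take $\rho_0$ in Subsection~\ref{approx} so small that
\begin{equation}\label{wsmall}
\sum_{1\le j<n}\frac{w(c_j(t))}{D_j(t)}\le\frac{w(c)}2\qquad\text{if }D_j(t)\ge\frac{\lambda_0^j}{2K_0}\text{ for all }j<n.
\end{equation}
Let $\tau$ be small, and let $T$ be $[\tau,2\tau]$ or $[-2\tau,-\tau]$. It suffices to show that $f_t\in\cC_0$ for all $t\in T$ outside a set of measure $O(\tau^{1+\eta})$.

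\subsection{Dependence of the critical orbit on the parameter}

\begin{lemma}[Velocity of the critical orbit]\label{velocity}
Let $|t|\le2\tau$, and let $D_j(t)\ge\lambda_0^j/2K_0$ for $j<n$. Then
$$\bigl|\partial_tc_n(t)-(f_t^{n-1})'(c_1(t))\,\Sigma\bigr|\le\tau^{-1/4}|c_n(t)|$$
for a number $\Sigma$ with $|\Sigma|\lesssim\tau^{k-1}$. If $t\in T$, then also $\Sigma/(J_kt^{k-1})\gtrsim1$.
\end{lemma}

\begin{proof}
Let $h_t=\id+a_k(f_t)$, and denote $\partial_t$ by a dot. The function $f_t\circ h_t-h_t\circ f$ is smooth in $t$ and equals $J_kt^kw+O(t^{k+1})$. Hence
$$\dot f_t\circ h_t+(f_t'\circ h_t)\dot h_t-\dot h_t\circ f=kJ_kt^{k-1}w+O(\tau^k).$$
Let $H_t$ be the interpolant of $h_t$ with a mesh $\asymp\tau^{2k}$ independent of $t$. By \eqref{interp}, the same formula holds for $H_t$, and $f_t\circ H_t=H_t\circ f+O(\tau^k)$. Also $\dot H_t$ has Lipschitz constant at most $\tau^{-1/4}/2$. So $H_t$ is a homeomorphism of $I$ with $|H_t'-1|\le\tau^{3/4}$.

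The function $b_t=\dot H_t\circ H_t^{-1}$ vanishes at $c$ and has Lipschitz constant at most $\tau^{-1/4}$. It follows that
$$e_t:=\dot f_t+f_t'b_t-b_t\circ f_t=kJ_kt^{k-1}w+O(\tau^{k-1/4}).$$
Along the critical orbit of $f_t$ we have $\dot c_{j+1}-b_t(c_{j+1})=f_t'(c_j)(\dot c_j-b_t(c_j))+e_t(c_j)$. This gives the inequality with $\Sigma=\sum_{j<n}e_t(c_j)/(f_t^j)'(c_1)$. The bounds on $\Sigma$ follow from \eqref{wsmall}.
\end{proof}

\begin{lemma}[Parameter distortion]\label{pardist}
There is $\theta_0\in(0,1/2)$ with the following property. Let $|t|,|t'|\le2\tau$, let $t$ be good up to time $n-1$ with $c_n(t)\ne c$, and suppose that
$$|t'-t|\,\tau^{k-1}\sum_{j=1}^nq_j(t)\le\theta_0.$$
Then $c_j(t')/c_j(t)$ and $D_j(t')/D_j(t)$ lie in $[1/2,2]$ for $1\le j\le n$.
\end{lemma}

\begin{proof}
Move the parameter from $t$ to $t'$. As long as the conclusion holds, Lemma~\ref{velocity} applies and gives
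$$\sum_{j=1}^n\Bigl(\bigl|\partial_t\log|c_j|\bigr|+\bigl|\partial_t\log|f_t'(c_j)|\bigr|\Bigr)\lesssim n\tau^{-1/4}+\tau^{k-1}\sum_{j=1}^nq_j(t).$$
Since $q_n(t)\gtrsim\lambda_0^n$, we have $|t'-t|\lesssim\min(\tau,\tau^{1-k}\lambda_0^{-n})$. So $n|t'-t|\lesssim\tau\log(1/\tau)$. The logarithms therefore change in total by $O(\theta_0+\tau^{1/2})$, which is less than $\log2$ for small $\theta_0$ and $\tau$.
\end{proof}

Let $n_0$ be the least integer with $n_0^2q_{n_0}(0)\ge\theta_0\tau^{-k}/4$. Since $q_j(0)\lesssim L^{2j}$, we have $n_0\gtrsim\log(1/\tau)$. Also $\sum_{j<n_0}q_j(0)\le\theta_0\tau^{-k}/2$. So Lemma~\ref{pardist}, based at the parameter $0$, gives
\begin{equation}\label{start}
D_j(t)\asymp D_j(0),\qquad D_j(t)\ge K_0^{-1}\lambda^j,\qquad q_j(t)\le4q_j(0)\qquad(j<n_0,\ t\in T).
\end{equation}
For $t\in T$ define
$$Z_n(t)=\tau^{-k}+\sum_{j=1}^nq_j(t),\qquad d_n(t)=\log\frac{Z_n(t)}{Z_{n-1}(t)},\qquad B_n(t)=\sum_{j\le n:\ d_j(t)\ge d_*}d_j(t),$$
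where $d_*$ is a large integer, chosen below. Let
$$\Omega_n=\{t\in T:B_j(t)\le\eps j\text{ for all }j\le n\}.$$
By \eqref{start}, $Z_{n_0-1}\le2\tau^{-k}$. So $B_{n_0-1}=0$ and $\Omega_{n_0-1}=T$.

\subsection{Growth of the derivative}

\begin{lemma}\label{growth}
Fix $d_*$. If $\tau$ is small enough, then for all $n$, every $t\in\Omega_n$ is good up to time $n$.
\end{lemma}

\begin{proof}
By \eqref{start} and induction, we may assume that $n\ge n_0$ and that $t$ is good up to time $n-1$. Put $g=f_t$ and drop $t$ from the notation. We shall choose $\delta$ small in terms of $d_*$, and then $\tau$ small in terms of $\delta$. Implied constants depend on none of the three.

Put $\nu_0=n_0$. Let $p_i=p(c_{\nu_i})$ if $|c_{\nu_i}|\le\delta$, and $p_i=0$ otherwise. Let $\nu_{i+1}$ be the first $j\ge\nu_i+p_i$ with $|c_j|\le\delta$. Thus $p_i=0$ can occur only for $i=0$. Let $\nu_l$ be the last of these times which is at most $n$. For $i\le l$ put
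$$u_i=1+\delta Z_{\nu_i}/D_{\nu_i-1}\ge1+\delta/|c_{\nu_i}|,\qquad Y_i=D_{\nu_i-1}\,u_i^{-1-\beta}.$$
We show that $Y_i$ grows exponentially. The choice of $n_0$ and \eqref{start} give $u_0\lesssim e^{d_{n_0}}n_0^2/|c_{n_0}(0)|$. By \eqref{late} and the choice of $\beta$,
\begin{equation}\label{Y0}
Y_0\gtrsim e^{-2d_{n_0}}n_0^{-4}D_{n_0}(0)\,|c_{n_0}(0)|^\beta\gtrsim e^{-2d_{n_0}}\lambda_1^{n_0}.
\end{equation}

Let $i<l$. Write $\nu=\nu_i$, $\nu'=\nu_{i+1}$, $p=p_i$, and
$$\Lambda_b=|(g^p)'(c_\nu)|,\qquad\Lambda=D_{\nu'-1}/D_{\nu-1}\gtrsim\sigma^{\nu'-\nu-p}\Lambda_b.$$
For $1\le j<p$, Lemma~\ref{bound}(a) gives $q_{\nu+j}\asymp q_\nu c_\nu^2q_j\lesssim q_\nu/j^2$. For $\nu+p\le j<\nu'$, Lemma~\ref{free} gives $q_j\lesssim\delta^{-1}\sigma^{j-\nu'}D_{\nu'-1}$. Hence $Z_{\nu'-1}\lesssim Z_\nu+D_{\nu'-1}/\delta$, and so
$$u_{i+1}\lesssim e^{d_{\nu'}}(1+u_i/\Lambda).$$
Since $p<n$, Lemma~\ref{bound} gives $1\lesssim\Lambda_b\lesssim1/|c_\nu|$. So $\min(\Lambda,u_i)\gtrsim\max(1,\delta\Lambda_b)$, and
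\begin{equation}\label{gain}
Y_{i+1}/Y_i\gtrsim e^{-2d_{\nu'}}\sigma^{\nu'-\nu-p}\,\Lambda_b\max(1,\delta\Lambda_b)^{1+\beta}.
\end{equation}

If $1\le p<n_0$, then \eqref{start} and Lemma~\ref{bound}(c) give $\Lambda_b\gtrsim\sigma^p$ and $p\gtrsim\log(1/\delta)$. If $p\ge n_0$, then Lemma~\ref{bound}(b) gives
$$\Lambda_b(\delta\Lambda_b)^{1+\beta}\gtrsim\delta^2p^{-3}\lambda_0^{(1+\beta/2)p}.$$
In both cases the exponential rate exceeds $\lambda_1$. Take $\delta$ small, and then $\tau$ small so that $n_0$ is large. Then \eqref{gain} yields, whenever $p\ge1$,
$$Y_{i+1}/Y_i\ge e^{2(d_*-d_{\nu'})}\lambda_1^{\nu'-\nu}.$$
If $p_0=0$, we use \eqref{gain} as it stands for $i=0$. Together with \eqref{Y0}, this gives
$$Y_l\gtrsim e^{-4d_*-2B_{\nu_l}}\lambda_1^{\nu_l}\ge e^{-4d_*}(\lambda_1e^{-2\eps})^{\nu_l}.$$

Finally, Lemma~\ref{bound}(a), followed by Lemma~\ref{free} if $n\ge\nu_l+p_l$, gives
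$$D_n\gtrsim\delta\,|c_{\nu_l}|\,D_{\nu_l-1}\lambda_0^{n-\nu_l}\ge\delta^2Y_l\lambda_0^{n-\nu_l}.$$
Since $\nu_l\ge n_0$ and $\lambda_1e^{-2\eps}>\lambda_0$, we get $D_n\ge\lambda_0^n$ for small $\tau$.
\end{proof}

\subsection{Measure of the excluded parameters}

\begin{proof}[Proof of Theorem~\ref{density}]
The constants in this proof do not depend on $d_*$. Let $n\ge n_0$ and $t\in\Omega_{n-1}$, so that $t$ is good up to time $n-1$. For $j\le n$ with $Z_j(t)<\infty$, put
$$\ell_j(t)=\theta_0\tau^{1-k}/Z_j(t)\le\tau,\qquad Q_j(t)=\{t'\in T:|t'-t|\le\ell_j(t)\}.$$
By Lemma~\ref{pardist}, $\ell_j(t')/\ell_j(t)\in[1/4,4]$ on $Q_j(t)$.

We claim that, for $n_0\le j\le n$ and $l\ge1$,
\begin{equation}\label{deep}
\{t'\in Q_{j-1}(t):d_j(t')\ge l\}\ \text{ lies in an interval of length }\lesssim e^{-l}\ell_{j-1}(t).
\end{equation}
On this set $|c_j(t')|\le y:=16e^{-l}D_{j-1}(t)/Z_{j-1}(t)$, and $y\lesssim\tau^kD_{j-1}(t)$. By Lemma~\ref{velocity}, at all points of $Q_{j-1}(t)$ where $|c_j|\le y$, the derivative $\partial_tc_j$ has the same sign and has size $\gtrsim\tau^{k-1}D_{j-1}(t)$. So these points form an interval of the length claimed. The argument also shows that only countably many $t\in\Omega_{n-1}$ have $c_n(t)=c$. We discard them.

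Fix times $n_0\le j_1<\dots<j_s\le n$ and integers $l_1,\dots,l_s\ge d_*$. Let $E$ be the set of $t\in\Omega_{n-1}$ with $d_{j_i}(t)\ge l_i$ for all $i$. We show by induction on $i$ that $E$ is covered by intervals $Q_{j_i}(t)$, $t\in E$, whose radii add up to at most $\tau\prod_{i'\le i}Ce^{-l_{i'}}$.

Let $Q$ be an interval of the previous cover, of radius $\ell$. (For $i=1$ take $Q=T$ and $\ell=\tau$.) For $t\in E\cap Q$ we have $\ell_{j_i-1}(t)\le4\ell$. By the Besicovitch covering lemma, $E\cap Q$ is covered by intervals $Q'=Q_{j_i-1}(t)$ whose radii add up to $O(\ell)$. Let $\ell'$ be the radius of one of them. By \eqref{deep}, $E\cap Q'$ lies in an interval of length $O(e^{-l_i}\ell')$, and $\ell_{j_i}\le4e^{-l_i}\ell'$ on $E\cap Q'$. A second use of the covering lemma completes the induction. Thus $|E|\le2\tau\prod_iCe^{-l_i}$.

Each $t\in\Omega_{n-1}\setminus\Omega_n$ belongs to such a set with $\sum l_i\ge\eps n/2$: take the times with $d_j\ge d_*$, and $l_i=\lfloor d_{j_i}\rfloor$. Summing over all choices,
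$$|\Omega_{n-1}\setminus\Omega_n|\le2\tau e^{-\eps n/4}\Bigl(1+\sum_{l\ge d_*}Ce^{-l/2}\Bigr)^n\le2\tau e^{-\eps n/8},$$
provided that $d_*$ is large. The sum over $n\ge n_0$ is $O(\tau^{1+\eta})$. By Lemma~\ref{growth}, $f_t\in\cC_0$ for all $t\in\bigcap_n\Omega_n$.
\end{proof}

\section{Proof of linear response}\label{secresponse}

In this section we prove Theorems~\ref{expansion} and~\ref{twomaps}. Fix $r\ge1$ and $m\ge2r+1$. We may assume that $r-1/2<\gamma<r$. We treat two situations together. In the first, $g=f_t$ belongs to a smooth family. In the second, $r=1$ and $g=f+tv$ with $\|v\|_{C^3}=1$, and the estimates are uniform in $v$. In both, $g\in\cC=\cC(K,\lambda)$, and $c_j$ means $c_j(f)$. Put
$$\tau=|t|,\qquad a=a_m(g),\qquad\Delta=\Delta_m(g),\qquad b=\tau^r+|\Delta|^{1/2}.$$
Then $|\Delta|\lesssim\tau$ and $\tau^r\le b\lesssim\tau^{1/2}$. We call a quantity \emph{negligible} if it is $O(\tau^\eta b)$.

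\begin{proposition}\label{compare}
There are $R_0=\mu,R_1,\dots,R_r\in(C^\gamma)^*$, independent of $t$, such that for $\|A\|_{C^\gamma}\le1$,
$$\mu_g(A)=\sum_{j=0}^rt^jR_j(A)+\kappa\bigl[U_A(c_1+\Delta)-U_A(c_1)\bigr]+O(\tau^\eta b).$$
The functional $R_1$ is given by \eqref{formula} with $\alpha=\cA v$.
\end{proposition}

\begin{proof}
By Lemma~\ref{picard} and Taylor's formula, there are $\alpha_j,F_j\in\cH$ such that $a=\sum_{j=1}^rt^j\alpha_j+O(\tau^{r+1})$ in $\cH$ and, for every $\beta<1$,
\begin{equation}\label{jets}
g'(x+a(x))=f'(x)+\sum_{j=1}^rt^jF_j(x)+O(\tau^{r+1}|x|^\beta).
\end{equation}
Here $\alpha_1=\cA v$ and $F_1=v'+f''\alpha_1$. For $r=1$ this uses only $C^3$ bounds. Define functions $\omega_j$ by the identity of formal power series
$$1+\sum_{j\ge1}t^j\omega_j=\Bigl(1+\sum_{j=1}^rt^jF_j/f'\Bigr)^{-1},$$
and put
$$u_0=\phi,\qquad u_j=\sum_{i=1}^j\cR\cL(\omega_iu_{j-i})\quad(1\le j\le r),\qquad\bar u=\sum_{j=0}^rt^ju_j.$$
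By Lemma~\ref{besov} and Proposition~\ref{resolvent}, the $u_j$ and the $\omega_iu_j$ with $i,j\le r$ are bounded in $\cB_s$ for some $s\in(0,1/2)$. Fix $\beta<1$ with $(r+1)(1-\beta)<s$.

\medskip
\noindent{\bf Step 1: The change of variables.}
We first concentrate the obstruction near $c$. Let $\rho=\tau^{1/8}$ and $\tilde a=a-\Delta\cA\xi_\rho$. We have $\cA\xi_\rho=O(\rho^{-2})$ in $\cH$. So $\tilde a-a=O(|\Delta|\tau^{-1/4})$ is negligible in $\cH$, and $\tilde a=O(\tau^{3/4})$. By \eqref{defA}, replacing $a$ by $\tilde a$ adds
$$\Delta\bigl(\xi_\rho-J(\xi_\rho)w\bigr)+O(\tau^{1/2}|\Delta|)$$
to the left side of \eqref{conj}. Recall that $J(\xi_\rho)=1+O(\rho^\eta)$, and note that $\tau^{m+1}\le\tau^2b^2$.

Let $H$ be the interpolant of $\id+\tilde a$ with mesh $\asymp\tau^N$. By \eqref{interp}, we can fix $N$ so that the interpolation error is $O(\tau^{2r+1})$ in $C^\beta$. Then \eqref{interp}, with an exponent close enough to $1$, gives $|H'-1|\le\tau^{2/3}$. So $H$ is a homeomorphism of $I$ fixing $c$ and $\pm1$, the function $H-\id-\sum_{j=1}^rt^j\alpha_j$ is negligible in $C^\beta$, and
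\begin{equation}\label{e}
e:=g\circ H-H\circ f=\Delta\xi_\rho+O(\tau^\eta b^2).
\end{equation}

Put $u=\phi_g\circ H$ and $\omega=f'/(g'\circ H)-1$. The function $u$ is bounded in $\cB_{1/2}$, and $|\omega|\lesssim\tau^{2/3}$. The function $H(x)/x$ is constant on the two cells next to $c$ and has derivative $O(\tau^{2/3}/|x|)$. Since $f'(x)/x$ and $g'(x)/x$ are $C^1$ and do not vanish, $\|\omega\|_{BV}\lesssim1$.

By \eqref{jets}, $1/(1+\omega)=1+\sum_{j=1}^rt^jF_j/f'+O(\tau^\eta b\,|x|^{\beta-1})$. Multiplying this by $(1+\omega)(1+\sum_{j=1}^rt^j\omega_j)$, we get
\begin{equation}\label{omega}
\Bigl|\omega(x)-\sum_{j=1}^rt^j\omega_j(x)\Bigr|\lesssim\tau^\eta b\,|x|^{-(r+1)(1-\beta)}.
\end{equation}

\medskip
\noindent{\bf Step 2: The defect is a translated spike.}
Let $\cD=u-\cL((1+\omega)u)$. This would vanish if $H$ were a conjugacy. Put $\kappa_g=\psi_g(c)\sqrt{2/|g''(c)|}$. We claim that
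\begin{equation}\label{defect}
\cD-\kappa_g(\Gamma_{c_1+\Delta}-\Gamma_{c_1})\quad\text{is negligible in }L^1.
\end{equation}

Let $f_\pm^{-1}$ be the two inverse branches of $f$. Define $T_\pm=g\circ H\circ f_\pm^{-1}=H+e\circ f_\pm^{-1}$ on $[-1,c_1]$, and $T_\pm=H+e(c)$ on $[c_1,1]$. Then
$$T_\pm'=1+O(\tau^{2/3}),\qquad T_\pm(c_1)=g(c),\qquad|T_\pm-H|\lesssim b^2.$$
With $\Phi_\pm=\cL_g(1_{\pm x>0}\,\phi_g)$, we have $\phi_g=\Phi_++\Phi_-$ and $\cL((1+\omega)u)=\sum_\pm\Phi_\pm\circ T_\pm$. Thus
$$\cD=\sum_\pm(\Phi_\pm\circ H-\Phi_\pm\circ T_\pm).$$
By Proposition~\ref{dens},
$$\Phi_\pm=\tfrac12\kappa_g\Gamma_{g(c)}+\Psi_\pm+\sum_{j\ge1:\ \pm c_j(g)>0}\cL_g\phi_{g,j},$$
where $\Psi_\pm=\cL_g(1_{\pm x>0}\psi_g)-\frac12\kappa_g\Gamma_{g(c)}$. We estimate the contribution of each term to $\cD$.

For $\pm x>0$ we have $\Psi_\pm(g(x))=F(x)/|x|$, where $F$ is bounded in $W^{1,1+\eta}$, and $F(c)=0$ by the choice of $\kappa_g$. Thus $\int_{|x|\le\ell}|F'|\lesssim\ell^\eta$. The part of $\Psi_\pm$ coming from $|x|\le\ell$ has $L^1$ norm $\lesssim\ell^{1+\eta}$, and the rest has variation $\lesssim\ell^{\eta-1}$. Taking $\ell=\eps^{1/2}$, we see that $\Psi_\pm$ is bounded in $\cB_{(1+\eta)/2}$. By Lemma~\ref{besov}(b), its contribution is $O(b^{1+\eta})$.

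By the same lemma and \eqref{late}, the terms with $|c_j(g)|\le\rho^{1/2}$ contribute $O(\rho^\eta b)$ in total.

If $|c_j(g)|>\rho^{1/2}$, then $\cL_g\phi_{g,j}$ is supported at distance $\gtrsim\rho$ from $g(c)$. The maps $H$ and $T_\pm$ move points by $O(\tau^{2/3})$. So the contribution of this term is supported where $c_1-y\gtrsim\rho$. There $|f_\pm^{-1}(y)|>\rho$, and \eqref{e} gives $|T_\pm-H|\lesssim\tau^\eta b^2$. By Lemma~\ref{besov}(b), these terms are negligible in total.

It remains to compare $\Gamma_{g(c)}\circ H-\Gamma_{g(c)}\circ T_\pm$ with $\Gamma_{c_1+\Delta}-\Gamma_{c_1}$. Where $|y-c_1|>b^2\tau^{-1/2}$, both are $O(b^2|y-c_1|^{-3/2})$, which has integral $O(\tau^{1/4}b)$. Near $c_1$ we use
$$\Gamma_{g(c)}\circ H=(1+O(\tau^{2/3}))\Gamma_{y_*},\qquad\Gamma_{g(c)}\circ T_\pm=(1+O(\tau^{2/3}))\Gamma_{c_1},$$
where $y_*=H^{-1}(g(c))=c_1+\Delta+O(\tau^\eta b^2)$ by \eqref{e}. On $|y-c_1|\le b^2\tau^{-1/2}$, the difference therefore has $L^1$ norm $\lesssim\tau^{2/3-1/4}b+\tau^{\eta/2}b$. This proves \eqref{defect}.

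\medskip
\noindent{\bf Step 3: Solving for $u$.}
Let $\nu=\int u\,dx=1+O(\tau^{2/3})$. By \eqref{Rid},
\begin{equation}\label{ueq}
u-\nu\phi=\cR\bigl(\cL(\omega u)+\cD\bigr).
\end{equation}
All functions to which we apply $\cR$ in this step are bounded in a fixed space $\cB_{s'}$. By \eqref{tame} and $b\ge\tau^r$, if such a function is negligible in $L^1$, then so is its image.

First, \eqref{ueq}, \eqref{defect} and \eqref{tame} give $\|u-\phi\|_1\lesssim\tau^{1/3}$. For $T=[-\tau^{1/6},\tau^{1/6}]$ it follows that $\mu_g(H(T))=\int_TuH'=\mu(T)+O(\tau^{1/3})$. By Proposition~\ref{dens}(c), $\kappa_g=\kappa+O(\tau^\eta)$. So \eqref{defect} holds with $\kappa$ in place of $\kappa_g$.

Next, the definition of the $u_j$ gives $\bar u-\phi=\cR\cL(\omega\bar u-\cE)$, where
$$\cE=\omega\bar u-\sum_{i\ge1,\ j\ge0,\ i+j\le r}t^{i+j}\omega_iu_j.$$
By \eqref{omega}, Lemma~\ref{besov}(a) and the choice of $\beta$, the function $\cE$ is negligible in $L^1$. The difference $z=u-\nu\bar u$ satisfies
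$$z=\cR\bigl(\cL(\omega z)+\cD+\nu\cL\cE\bigr).$$
By \eqref{tame}, for each small $\eps>0$,
$$\|z\|_1\le C_\eps(\tau^{2/3}\|z\|_1+b)^{1-\eps}\le C_\eps\tau^{-r\eps}(\tau^{2/3}\|z\|_1+b).$$
Hence $\|z\|_1\le C_\eps\tau^{-r\eps}b$. So $\cL(\omega z)$ is negligible, and therefore
\begin{equation}\label{z}
z-\kappa\,\cR(\Gamma_{c_1+\Delta}-\Gamma_{c_1})\quad\text{is negligible in }L^1.
\end{equation}

\medskip
\noindent{\bf Step 4: Integrating the observable.}
Let $\mathbf A(x)=\int_0^xA$. Then
$$\mu_g(A)=\int(\mathbf A\circ H)'u\,dx=\nu\sum_{j=0}^rt^j\int u_j\,d(\mathbf A\circ H)+\int(A\circ H)H'z\,dx.$$
Since $(A\circ H)H'=A+O(\tau^{1/3})$, \eqref{z} shows that the last term is $\kappa[U_A(c_1+\Delta)-U_A(c_1)]$ up to a negligible error.

For the term of index $j$, put $n=r-j$ and $a_H=H-\id$. Taylor's formula gives
\begin{equation}\label{taylor}
\mathbf A\circ H=\sum_{i=0}^n\frac{\mathbf A^{(i)}a_H^i}{i!}+a_H^nG_n,
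\end{equation}
where $n!\,G_n$ is an average of the functions $\mathbf A^{(n)}\circ(\id+\theta a_H)-\mathbf A^{(n)}$, $\theta\in[0,1]$.

If $j\ge1$, then $G_n$ has bounded Lipschitz constant and supremum $O(\tau^\eta)$. So it is $O(\tau^\eta)$ in $C^\beta$, and Lemma~\ref{besov}(c) applies because $\beta+s>1$. If $j=0$, then $G_r$ is bounded in $C^{\gamma-r+1}$ and has supremum $O(\tau^\eta)$. So it is $O(\tau^\eta)$ in $C^{\beta_0}$ for a fixed $\beta_0$ with $1/2<\beta_0<\min(\beta,\gamma-r+1)$. Lemma~\ref{besov}(c) applies again, because $u_0\in\cB_{1/2}$.

Recall that $a_H=\sum t^i\alpha_i$ up to a negligible error in $C^\beta$. So in both cases the remainder in \eqref{taylor} makes a negligible contribution. Expanding the other terms in $t$, we obtain
$$\mu_g(A)=\nu\sum_{j=0}^rt^j\tilde R_j(A)+\kappa\bigl[U_A(c_1+\Delta)-U_A(c_1)\bigr]+O(\tau^\eta b),$$
with $\tilde R_j\in(C^\gamma)^*$, $\tilde R_0=\mu$ and $\tilde R_1(A)=\int\phi\,d(A\alpha_1)+\int Au_1\,dx$.

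For $A=1$ we have $U_A=0$. So $\nu=1/\sum_jt^j\tilde R_j(1)$ up to a negligible error. Expanding this quotient proves the proposition, with $R_1(A)=\tilde R_1(A)-\mu(A)\tilde R_1(1)$. Since $u_1=-\cR\cL(\phi F_1/f')$ has integral zero, this is \eqref{formula}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{expansion}]
If $k<\infty$, take $m\ge\max(k,2r+1)$. By \eqref{Deltat}, $b\lesssim\tau^{\min(r,k/2)}$. By \eqref{Uholder}, replacing $\Delta$ by $J_kt^k$ costs $O(\tau^{k/2+\eta})$. If $k=\infty$, then $\Delta=O(\tau^{2r+2})$. So $b\lesssim\tau^r$, and the bracket in Proposition~\ref{compare} is $O(\tau^{r+\eta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{twomaps}]
Take $r=1$, $m=3$ and $\tau=\|g-f\|_{C^3}$. Suppose first that $g\in\cC$ is topologically conjugate to $f$. We claim that $|\Delta|\lesssim\tau^{2+\eta}$.

Put $y_n=H(c_n)$. For $n\ge1$, the points $y_n$ and $c_n(g)$ lie on the same side of $c$. On each side, negative Schwarzian derivative gives $g[x,y]^2\ge g'(x)g'(y)$ (see \cite{dMvS}), where $g[x,x]=g'(x)$. So the products $P_n=\prod_{j=1}^ng[c_j(g),y_j]$ satisfy
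$$P_n^2\ge D_n(g)D_n(f)(1-C\tau^{2/3})^n\gtrsim\lambda^n.$$
Since $g(y_n)=y_{n+1}+e(c_n)$, we have $c_{n+1}(g)-y_{n+1}=P_n\sum_{j=0}^ne(c_j)/P_j$. The left side is bounded, so $\sum_{j\ge0}e(c_j)/P_j=0$. By \eqref{e} and \eqref{late}, this gives $|\Delta|\lesssim\tau^\eta(\tau^2+|\Delta|)$, which proves the claim.

For a general $g\in\cC$ we have $d(g)\le\tau$. Since $\Delta_m$ is Lipschitz, the claim gives $|\Delta|\lesssim d(g)+\tau^{2+\eta}$. The theorem now follows from Proposition~\ref{compare} and \eqref{Uholder}, used with an exponent close enough to $1/2$.
\end{proof}

\section{Proof of Theorem~\ref{sharp}: failure of the Taylor expansion}\label{secsharp}

In this section only the map $f$ is iterated. We rescale $U_A$ near $c_1$, at scales which $f$ brings to unit size with bounded distortion.

\subsection{Hyperbolic times}

Let $M\ge2$. We call $n\ge0$ an \emph{$M$-hyperbolic time} for $y$ if
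$$|f^j(y)|\,|(f^{n-j})'(f^j(y))|\ge M^{-1}e^{(n-j)/M}\qquad(0\le j<n).$$
We call it \emph{$M$-regular} if, in addition, for each $1\le i\le n$ there is an $M$-hyperbolic time $n'$ with $i\le n-n'\le Mi$.

Let $n$ be $M$-hyperbolic for $y$, and let $x\in I$ satisfy
\begin{equation}\label{ball}
|x-y|\le r_M/|(f^n)'(y)|,
\end{equation}
where $r_M>0$ is small. The induction in the proof of Lemma~\ref{bound} gives, for $j<n$,
\begin{equation}\label{hypdist}
\frac{|f^j(x)-f^j(y)|}{|f^j(y)|}\le2r_MMe^{-(n-j)/M}\le\frac12,\qquad\frac12\le\frac{(f^{j+1})'(x)}{(f^{j+1})'(y)}\le2.
\end{equation}
It also gives $|(f^n)''(x)|\le C_M|(f^n)'(x)|^2$.

\begin{lemma}[Existence of regular times]\label{regular}
\begin{itemize}
\item[(a)] The point $c_1$ has infinitely many $M$-regular times, for some $M$.
\item[(b)] The same holds for Lebesgue almost every $y\in I$, with $M$ depending on $y$.
\item[(c)] If $n$ is $M$-regular for $y$, if $x$ satisfies \eqref{ball}, and if $N$ is $M'$-regular for $f^n(x)$, then $n+N$ is $8MM'$-regular for $x$.
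\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\varrho=\limsup\frac1n\log D_n>0$. For $\theta<1$, call $n$ a \emph{$\theta$-record} if $D_n\ge e^{\theta\varrho(n-j)}D_j$ for all $j\le n$. There are infinitely many $\theta$-records.

For $1\le i\le p(x)$, Lemma~\ref{bound} gives $x^2D_{i-1}\lesssim1$. Hence $|(f^i)'(x)|\lesssim|x|^{0.1}D_{i-1}^{0.55}$. Together with Lemma~\ref{bound}(b) and (c), this gives $\delta>0$ such that, for $0<|x|\le\delta$ and $p=p(x)$,
\begin{equation}\label{slow}
|(f^i)'(x)|\le e^{0.6\varrho i}\quad(1\le i\le p),\qquad|x|\,|(f^p)'(x)|\ge e^{-0.1\varrho p}|f^p(x)|.
\end{equation}

Let $n$ be a $0.8$-record, let $j<n$, and put $x=f^j(c_1)$ and $N=n-j$. Then $|(f^N)'(x)|\ge e^{0.8\varrho N}$. If $|x|\le\delta$, then \eqref{slow} forces $p(x)<N$, and we can repeat the argument at $f^{p(x)}(x)$. So after consecutive bound periods of total length $P$, with $0\le P<N$, the orbit of $x$ is outside $[-\delta,\delta]$. By \eqref{slow},
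$$|x|\,|(f^N)'(x)|=|x|\,|(f^P)'(x)|\cdot\frac{|(f^N)'(x)|}{|(f^P)'(x)|}\ge\delta e^{-0.1\varrho P}e^{0.8\varrho N-0.6\varrho P}\ge\delta e^{0.1\varrho N}.$$
Thus all $0.8$-records are $M$-hyperbolic, for one value of $M$.

Now let $n$ be a $0.9$-record and $1\le i\le n$. Let $n'$ maximise $e^{-0.8\varrho j}D_j$ over $0\le j\le n-i$. Then $n'$ is a $0.8$-record, and
$$e^{0.9\varrho(n-n')}\le D_n/D_{n'}\le L^iD_{n-i}/D_{n'}\le L^ie^{0.8\varrho(n-n')}.$$
So $n-n'\lesssim i$, and $n$ is regular.

(b) Consider the natural extension of $(f,\mu)$, whose points are the full orbits $(x_i)_{i\in\mathbb Z}$. It is ergodic. Let $G$ be the set where $|x_{-i}|\ge\eps\sigma_0^{-i/4}$ for all $i\ge1$. By Proposition~\ref{dens}(c), $G$ has positive measure for small $\eps$. By \eqref{nowicki}, the times at which an orbit visits $G$ are hyperbolic, with a uniform constant.

By Birkhoff's theorem for the inverse map, there are $M$ and a subset $G'\subset G$ of positive measure whose points visit $G$ at some time in $[-Mi,-i]$, for every $i\ge1$. Visits to $G'$ are regular times (use $n'=0$ when the earlier visit occurs at a negative time). This proves the claim for $\mu$-almost every $y$. The set of points having the stated property is completely invariant, up to a countable set. By ergodicity of Lebesgue measure, it has full measure.

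(c) By \eqref{hypdist}, each $M$-hyperbolic time $n'\le n$ of $y$ is $8M$-hyperbolic for $x$. By the chain rule, $n+N'$ is then $8MM'$-hyperbolic for $x$ whenever $N'$ is $M'$-hyperbolic for $f^n(x)$. For $i\le N$, use the regularity of $N$. For $i>N$, use the regularity of $n$, with $i-N$ in place of $i$.
\end{proof}

\subsection{Rescaling the function $U_A$}

\begin{lemma}[Rescaled limits]\label{blowup}
Let $A$ be H\"older. Let $y_l\to c_1$, and let $n_l\to\infty$ be $M$-regular times for $y_l$. Put $\delta_l=r_M/|(f^{n_l})'(y_l)|$ and
$$\Lambda_l(s)=f^{n_l}(y_l+\delta_ls),\qquad W_l(s)=\delta_l^{-1/2}\bigl(U_A(y_l+\delta_ls)-U_A(y_l)\bigr).$$
Along a subsequence, $\Lambda_l$ converges in $C^1([-1,1])$ to a diffeomorphism $\Lambda$ onto its image, and $W_l$ converges uniformly on $[-1/4,1/4]$ to a continuous function $W$. If $W\equiv0$, then $A$ is degenerate.
\end{lemma}

\begin{proof}
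Put $B(\varphi)=\int A\,\cR\varphi\,dx$ and $S_n=\sum_{j<n}\bar A\circ f^j$. By \eqref{Rid},
\begin{equation}\label{birkhoff}
B(\varphi)=\int S_n\varphi\,dx+B(\cL^n\varphi).
\end{equation}
Let $I_l=(I-y_l)/\delta_l$, which contains $[-1,1]$ for large $l$. For a function $\chi$ on $I_l$ put
$$\chi^l(x)=\delta_l^{-1}\chi\bigl((x-y_l)/\delta_l\bigr),\qquad B_l(\chi)=B(\chi^l)-S_{n_l}(y_l)\int_{I_l}\chi.$$
We have $\int_{I_l}(\Gamma_s-\Gamma_0)=O(\delta_l^{1/2})$ and $n_l\delta_l^{1/2}\to0$. So for $|s|\le1/4$,
\begin{equation}\label{split}
W_l(s)=B_l\bigl(\xi(\Gamma_s-\Gamma_0)\bigr)+B_l\bigl((1-\xi)(\Gamma_s-\Gamma_0)\bigr)+o(1).
\end{equation}

\emph{The second term of \eqref{split}.} Let $R\ge1$, and let $\chi$ be supported in $[-R,R]\cap I_l$, with $\sup|\chi|+\var\chi\le1/R$. We claim that
\begin{equation}\label{far}
|B_l(\chi)|\lesssim R^{1/4}.
\end{equation}
Let $i=\lceil M\log(MR)\rceil$. If $i\le n_l$, take a hyperbolic time $n'$ with $i\le n_l-n'\le Mi$. The support of $\chi^l$ then satisfies \eqref{ball} for $n'$. If $i>n_l$, take $n'=0$. In both cases $n_l-n'\lesssim\log(2R)$.

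By \eqref{hypdist}, $|S_{n'}-S_{n_l}(y_l)|\lesssim\log(2R)$ on the support of $\chi^l$. Moreover $\cL^{n'}\chi^l$ has $L^1$ norm at most $2$ and $BV$ norm $\lesssim L^{n_l-n'}\lesssim R^C$. Now \eqref{far} follows from \eqref{birkhoff} at time $n'$, and from \eqref{tame} with a small $\eps$.

For $j\ge1$, cut $(1-\xi)\partial_s^j\Gamma_s$ into pieces supported in $\{R/2\le|x|\le R\}$, $R=1,2,4,\dots$. By \eqref{far}, the piece at scale $R$ contributes $O(R^{3/4-j})$, which is summable. So the second term of \eqref{split} is bounded in every $C^j([-1/4,1/4])$. Along a subsequence it converges to a $C^\infty$ function.

\emph{The first term of \eqref{split}.} Put $G_l(s)=S_{n_l}(y_l+\delta_ls)-S_{n_l}(y_l)$. By \eqref{hypdist}, the $G_l$ are uniformly H\"older on $[-1,1]$, and $|\Lambda_l'|\asymp1$. The $\Lambda_l$ are also bounded in $C^2$. We may assume that $G_l\to G$ uniformly and $\Lambda_l\to\Lambda$ in $C^1$, with $\Lambda'$ Lipschitz.

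Write $\Lambda_*\chi=(\chi/|\Lambda'|)\circ\Lambda^{-1}$, extended by zero. Let $\chi\in\cB_{1/2}$ be supported in $[-1,1]$. The functions $(\Lambda_l)_*\chi$ are bounded in $\cB_{1/2}$ and converge to $\Lambda_*\chi$ in $L^1$. By \eqref{birkhoff} and \eqref{tame},
\begin{equation}\label{Binf}
B_l(\chi)=\int G_l\chi+B((\Lambda_l)_*\chi)\ \longrightarrow\ B_\infty(\chi):=\int G\chi+B(\Lambda_*\chi).
\end{equation}
The same bounds show that the functions $s\mapsto B_l(\xi\Gamma_s)$ are equicontinuous. So $W_l$ converges uniformly, and $W(s)-B_\infty(\xi\Gamma_s)$ is $C^\infty$.

\emph{The case $W\equiv0$.} The function $s\mapsto B_\infty(\xi\Gamma_s)$ is the convolution of the compactly supported distribution $\xi B_\infty$ with $x_+^{-1/2}$. It is now $C^\infty$ on $(-1/4,1/4)$, and it vanishes for $s<-1$. A second convolution with $x_+^{-1/2}$ preserves this local smoothness, because the kernel is smooth away from $0$. By Abel's identity $x_+^{-1/2}*x_+^{-1/2}=\pi1_{x>0}$, the result is a primitive of $\pi\xi B_\infty$. So $B_\infty$ is a smooth function on $(-1/4,1/4)$.

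By \eqref{Binf}, there are then an open interval $T$ and a continuous function $B_T$ on $T$, such that $B(\chi)=\int B_T\chi$ for all $\chi\in BV$ with compact support in $T$. If $c\notin T$, then \eqref{birkhoff} shows that $f(T)$ has the same property, and that
\begin{equation}\label{cobound}
B_T=\bar A+B_{f(T)}\circ f.
\end{equation}
Some iterate of $T$ contains $c$, so we may assume that $c\in T$. A periodic orbit meeting $T$ avoids $c$. Apply \eqref{cobound} on small intervals along this orbit and add. The sum of $\bar A$ over the orbit is zero, so $A$ is degenerate.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Suppose that such a polynomial exists. By Theorem~\ref{expansion} with $r=\lceil k/2\rceil$, and since $\kappa>0$, there is a polynomial $P_1$ with
$$U_A(c_1+J_kt^k)-U_A(c_1)=P_1(t)+o(|t|^{k/2})\qquad(t\in E).$$
By \eqref{Uholder}, $P_1$ has no terms of degree less than $k/2$.

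Apply Lemma~\ref{blowup} with $y_l=c_1$ and the times given by Lemma~\ref{regular}(a). Put $\tau_l=(\delta_l/4|J_k|)^{1/k}$. After passing to a subsequence, and replacing $t$ by $-t$ if necessary, we have $|E\cap[0,\tau_l]|\gtrsim\tau_l$. The image $E_l$ of this set under $t\mapsto J_kt^k/\delta_l$ lies in $[-1/4,1/4]$ and has measure $\gtrsim1$. On $E_l$ we have $W_l(s)=a|s|^{1/2}+o(1)$, for a fixed constant $a$. Hence $W(s)=a|s|^{1/2}$ on the set $Z=\limsup E_l$, which has positive measure.

We now rescale a second time. By Lemma~\ref{regular}(b), there is a density point $s_0\in Z$, with $0<|s_0|<1/4$, such that $\Lambda(s_0)$ has $M'$-regular times $N_i\to\infty$ for some $M'$. Fix $i$. For large $l$, the time $N_i$ is $2M'$-regular for $\Lambda_l(s_0)$. By Lemma~\ref{regular}(c), $n_l+N_i$ is then $16MM'$-regular for $c_1+\delta_ls_0$.

Write the scale which Lemma~\ref{blowup} attaches to this point and this time as $\ell_i\delta_l$. For large $l$ we have $\ell_i\asymp1/|(f^{N_i})'(\Lambda(s_0))|$. So we can choose $l=l(i)\ge i$ with $\sup|W_l-W|\le\ell_i$, and $\ell_i\to0$ as $i\to\infty$. The corresponding rescaled function is
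$$\widetilde W_i(s)=\ell_i^{-1/2}\bigl(W_{l(i)}(s_0+\ell_is)-W_{l(i)}(s_0)\bigr).$$
It is $O(\ell_i^{1/2})$ whenever $s_0+\ell_is\in Z$. Since $s_0$ is a density point of $Z$, the functions $\widetilde W_i$ tend to $0$ in measure on $[-1/4,1/4]$. By Lemma~\ref{blowup}, $A$ is degenerate, which is a contradiction.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{besov} on the spaces $\cB_s$}

(a) The infimum in the definition of the norm is at most $\min(\|\varphi\|_1,\eps^s\|\varphi\|_{(s)})$, which gives the first inequality. Since $\sup|\chi|\lesssim\|\chi\|_{BV}$, we have $\int_{|x|\le\eps}|\varphi|\lesssim\eps^s\|\varphi\|_{(s)}$. Summing over dyadic $\eps$ gives the second inequality. The two operations named are bounded on $L^1$ and on $BV$, hence on $\cB_s$.

(b) For $\chi\in BV$ and $y\in E$, the difference $|\chi(T_1y)-\chi(T_2y)|$ is at most the variation of $\chi$ on $[T_1y-\eps,T_1y+\eps]$. The integral of this variation is $\lesssim\eps\|\chi\|_{BV}$. Also $\|(\varphi-\chi)\circ T_i\|_1\le2\|\varphi-\chi\|_1$. Take the infimum over $\chi$.

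For (c) and (d), let $\|\varphi\|_{(s)}=1$. By mollification, the infimum may be taken over $W^{1,1}$. Choose $\varphi_i\in W^{1,1}$, with $\varphi_0=0$, such that $\|\varphi-\varphi_i\|_1+2^{-i}\|\varphi_i\|_{BV}\lesssim2^{-is}$. The functions $\chi_i=\varphi_{i+1}-\varphi_i$ satisfy
$$\|\chi_i\|_1\lesssim2^{-is},\qquad\|\chi_i\|_{BV}\lesssim2^{i(1-s)}.$$
The difference between two choices of $\varphi_i$ obeys the same bounds. So the limits below do not depend on the choice, nor on $s$.

(c) Split $F$ into its interpolant of mesh $2^{-i}$ and a remainder, and integrate the remainder by parts. By \eqref{interp},
$$\Bigl|\int\chi_i\,dF\Bigr|\lesssim\bigl(2^{i(1-\beta)}\|\chi_i\|_1+2^{-i\beta}\|\chi_i\|_{BV}\bigr)\|F\|_{C^\beta}\lesssim2^{-i(\beta+s-1)}\|F\|_{C^\beta}.$$
We define $\int\varphi\,dF=\lim\int\varphi_i\,dF$.

(d) By (a),
$$\|T\chi_i\|_{(s/3)}\le\|T\chi_i\|_1^{1-2s/3}\|T\chi_i\|_{(1/2)}^{2s/3}\lesssim2^{-i(s/3-\eps)}.$$
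This is summable for $\eps<s/3$, and we define $T\varphi=\lim T\varphi_i$. Using boundedness on $\cB_{\eps s}$, we get $\|T\varphi\|_1\lesssim\|\varphi\|_{(\eps s)}$. Then (a) gives \eqref{tame}.

(e) The operator $\cL$ is bounded on $L^1$. On $|x|\ge\eps^{1/2}$, the function $1/|f'|$ has supremum and variation $\lesssim\eps^{-1/2}$. Hence $\|\cL\chi\|_{(1/2)}\lesssim\|\chi\|_{BV}$.

If $F\in\cH$, then $F/f'$ lies in every $L^q$ with $q<\infty$. H\"older's inequality gives the second condition of admissibility. Let $F_\ell$ be the interpolant with mesh $\ell\asymp\eps$. Then $|F-F_\ell|\lesssim\min(\ell,|x|)^{3/4}$ and $|F_\ell'|\lesssim\ell^{-1/4}$, and $F_\ell(x)/x$ is constant on the two cells next to $c$. Therefore
$$\|(F-F_\ell)/f'\|_1+\eps\|F_\ell/f'\|_{BV}\lesssim\eps^{3/4}\log(2/\eps),$$
which gives the first condition. \qed

\end{document}
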